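\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\score}{\operatorname{score}}
\newcommand{\paths}{\operatorname{paths}}

\title{Monotone Submodularity Is Exponentially Hard to Test}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Seshadhri and Vondr\'ak showed that submodularity of $f:2^{[n]}\to\mathbb{R}$ can be tested with $2^{O(\sqrt n\log n)}$ queries, and Palit and Yoshida showed that $2^{\Omega(\sqrt n)}$ queries are needed.
Most applications also require $f$ to be monotone or nonnegative.
We show that either requirement raises the query complexity to $2^{\Theta(n)}$, at constant distance and for adaptive testers with two-sided error.
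The same holds for $k$-submodularity for every fixed $k\ge2$, which answers a question of Haris and Palit.
\end{abstract}

\section{Introduction}

A function $f:2^{[n]}\to\mathbb{R}$ is \emph{submodular} when $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all sets $S$ and $T$.
It is \emph{monotone} when $S\subseteq T$ implies $f(S)\le f(T)$, and \emph{normalized} when $f(\emptyset)=0$.
The functions with all three properties are the rank functions of polymatroids.
They are also the standard objectives of greedy maximization~\cite{NWF78} and the submodular valuations of combinatorial auctions~\cite{LLN06}.
Maximization algorithms that do without monotonicity usually assume nonnegativity~\cite{FMV11}.

Can such assumptions be checked through a value oracle?
An \emph{$\varepsilon$-tester} for a class $\mathcal P$ must accept the members of $\mathcal P$ and reject the functions that differ from every member on at least an $\varepsilon$ fraction of the sets, in both cases with probability at least $2/3$.
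For the class of all real-valued submodular functions and constant $\varepsilon$, Seshadhri and Vondr\'ak~\cite{SV14} gave a tester with $2^{O(\sqrt n\log n)}$ queries.
Palit and Yoshida~\cite{PY26} recently proved a nearly matching lower bound of $2^{\Omega(\sqrt n)}$.

Since monotonicity can be tested with $O(n/\varepsilon)$ queries~\cite{CS13}, one might expect monotone submodularity to have a subexponential tester as well.
We show that it has none.

\begin{theorem}\label{thm:main}
There are constants $\varepsilon,\gamma>0$ such that, for all large $n$, every $\varepsilon$-tester for monotone submodularity makes at least $2^{\gamma n}$ queries.

More generally, let $\mathcal P$ be a class of submodular functions that contains all normalized monotone submodular functions with values in $[0,1]$.
The bound holds for $\mathcal P$ if all its members are monotone, or if all its members satisfy $f(\emptyset)\ge0$.
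\end{theorem}

The theorem applies to adaptive testers with two-sided error.
It covers polymatroid rank functions, and also nonnegative, normalized and $[0,1]$-valued submodular functions.
Thus the subexponential tester of~\cite{SV14} relies on the freedom to lower the single value $f(\emptyset)$.
The bound is optimal up to the constant $\gamma$, which we have not tried to optimize.
All our hard inputs are themselves normalized, monotone and $[0,1]$-valued, and their values are rationals with $O(n\log n)$ bits.

The construction also settles the corresponding question for $k$-submodular functions, which are defined in Section~\ref{sec:prelims}.
Haris and Palit~\cite{HP26} asked whether these can be tested with subexponentially many queries.
Proving any nontrivial lower bound for $k\ge2$ is listed as open in~\cite{HP26,PY26}.

\begin{theorem}\label{thm:k}
For every $k\ge2$ there are $\varepsilon,\gamma>0$ such that, for all large $n$, every $\varepsilon$-tester for $k$-submodularity of $f:\{0,\dots,k\}^n\to\mathbb{R}$ makes at least $2^{\gamma n}$ queries.
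The same holds for monotone $k$-submodularity.
\end{theorem}

\subsection{Related work}

\paragraph{Testing submodularity in Hamming distance.}
The problem goes back to Parnas, Ron and Rubinfeld~\cite{PRR03}; see~\cite{PY26} for its history.
The closest works are~\cite{SV14} and~\cite{PY26}, and we borrow from both.
From~\cite{SV14} we take the use of two special coordinates to carry the violations, and the propagation of a change through a cube on which the function is modular.
From~\cite{PY26} we take the idea of placing a violation where two random labels match, and the use of a second moment to bound the overlap between forced changes.
In~\cite{PY26} the relevant violations lie near the middle layer, where changes spread over only about $\sqrt n$ layers.
Ours lie $\Omega(n)$ layers away from it.

\paragraph{Combining constraints.}
Testability is not preserved under intersection in general~\cite{GGR98}, and Theorem~\ref{thm:main} gives a natural example.
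Haris and Palit~\cite{HP26} gave subexponential testers for each of the two conditions that characterize $k$-submodularity, and observed that the two repair procedures conflict.
Theorem~\ref{thm:k} shows that no other approach gives a subexponential tester either.
Bhaskar and Kumar~\cite{BK20} found a similar gap between upper bounds for subadditive functions: $2^{\tilde O(\sqrt n)}$ queries without monotonicity, and $2^{n/2+o(n)}$ with it.

\paragraph{Other distances and small ranges.}
In $\ell_p$ distance, submodularity and $k$-submodularity of $[0,1]$-valued functions are testable with a number of queries independent of $n$~\cite{BB17,HP26}.
Polynomially many queries suffice in Hamming distance when the range is $\{0,\dots,r\}$ for constant $r$~\cite{RY13}.
Our violations are very small compared with the range, so these results do not apply to them.

\subsection{Open questions}

\paragraph{The base of the exponential.}
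Appendix~\ref{app:tester} gives a tester for monotone submodularity with $O(n^2(3/2)^n/\varepsilon)$ queries.
Is the base $3/2$ optimal for small $\varepsilon$?

\paragraph{Polynomially bounded values.}
Our functions use $\Theta(n)$ different scales.
Does a bound of $2^{\Omega(n)}$ hold for integer values bounded by a polynomial in $n$?

\subsection{Technical overview}

We work with $F(T):=-f([n]\setminus T)$, which is monotone and supermodular exactly when $f$ is monotone and submodular.
Our functions $F$ vanish on a constant fraction of the domain, so every monotone $G$ close to $F$ has $G(\emptyset)\le0$.
This inequality is the only consequence of monotonicity that we use.

\paragraph{Where to put the violations.}
A violated square can be repaired by raising $F$ on all sets above it, or on all sets below it~\cite{SV14}.
For a square far below the middle layer, the second repair is much cheaper, but it raises $F(\emptyset)$.
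We therefore divide the coordinates into blocks of constant size, and place the violations at \emph{thin} sets, which have at most one element per block.
Each violated square is spanned by two \emph{action coordinates}.
To repair it, $G$ must go below $F$ at one of the corners $10,01$, or above $F$ at one of the corners $00,11$.
Thin sets have negligible measure, so the task is to make both options force changes at typical sets.

\paragraph{Why values cannot be lowered.}
We scan each nonempty block until we find an element of the input set.
The elements found form a thin set $t$, and the inputs with outcome $t$ form a subcube with bottom $t$, the \emph{cell} of $t$.
We extend a supermodular function from the thin sets to all sets so that it is modular on every cell.
Lowering the value at $t$ then changes a constant fraction of its cell, and the cells partition the domain.

\paragraph{Why values cannot be raised.}
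With the action coordinates set to $00$ or $11$, our function is a sum over blocks.
An upper bound on $G$ at the empty set then gives upper bounds below most typical sets.
For $00$ this upper bound is the hypothesis $G(\emptyset)\le0$, and we must transfer it to $11$.
We let a block count only if it is reached by a path in a \emph{control network} of constant out-degree, whose nodes are further coordinates.
The marginal value of a node is zero whenever its children are absent, which happens with constant probability.
So $G$ inherits these zero marginals, and they carry the upper bound through the network one node at a time.

\paragraph{Hiding the violations.}
There are two groups of blocks, one used at the corner $10$ and one at $01$.
In each, the outcome of the scan has one of $N=2^{\Omega(n)}$ colors, and a random injection maps colors to \emph{keys}.
A third group of blocks compares keys, and a violation arises only when the two keys are equal.
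The two injections have disjoint images in the YES distribution and equal images in the NO distribution.
Telling these cases apart takes about $\sqrt N$ evaluations.

For the violations to matter, the likely outcomes of any one color must lie below a constant fraction of all typical sets.
We achieve this by letting the scanning order in each block be a random function of the earlier outcomes.
A typical set then contains exponentially many likely outcomes besides its own.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation.}
Let $a_+:=\max(a,0)$. Random objects are written in bold.
For a fixed $p\in(0,1/2]$, let $\mu$ be the distribution on subsets that includes each element independently with probability $p$; the ground set will be clear from context.
Under $\mu$, every pattern on $r$ coordinates has probability at least $p^r$.

\paragraph{Supermodularity and squares.}
For distinct $x,y\notin X$, the \emph{slack} of $F$ on the square spanned by $x,y$ at $X$ is
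\[
F(X\cup\{x,y\})+F(X)-F(X\cup\{x\})-F(X\cup\{y\}).
\]
The function $F$ is \emph{supermodular} if all slacks are nonnegative, and \emph{modular} if all are zero.
Supermodularity is equivalent to submodularity of $-F$, and to the condition that
$F(X\cup S)-F(X)\le F(X'\cup S)-F(X')$ whenever $X\subseteq X'$ and $S\cap X'=\emptyset$.
A product of nonnegative monotone supermodular functions is supermodular.

The next lemma is a version for blocks of~\cite[Lemma~3.5]{SV14} and of its weighted form in~\cite{PY26}.

\begin{lemma}[Propagation]\label{lem:prop}
Let $g$ be supermodular on $2^W$ with $g(\emptyset)<0$, and partition $W$ into parts.
Suppose $\mathbf X\subseteq W$ is chosen independently in each part, and every pattern on a part has probability at least $\alpha\in(0,1]$.
Then $\Pr[g(\mathbf X)\ne0]\ge\alpha$.
\end{lemma}
\begin{proof}
Induct on the number of parts; the case of no parts is trivial.
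If $g(S)<0$ for every subset $S$ of the first part, condition on that part and apply the induction hypothesis.
Otherwise $g(S)>g(\emptyset)$ for some such $S$.
Then $g(S\cup X)>g(X)$ for every $X$ disjoint from the first part, so one of these two values is nonzero.
Conditioning on all the other parts gives the bound.
\end{proof}

\paragraph{$k$-submodularity.}
For $x,y\in\{0,\dots,k\}^n$, let $(x\sqcap y)_i$ be $x_i$ if $x_i=y_i$, and $0$ otherwise.
Let $(x\sqcup y)_i$ be $0$ if $x_i$ and $y_i$ are distinct and nonzero, and $\max(x_i,y_i)$ otherwise.
A function $f$ is \emph{$k$-submodular} if $f(x)+f(y)\ge f(x\sqcap y)+f(x\sqcup y)$ for all $x,y$.
It is \emph{monotone} if changing a zero coordinate never decreases it.
For $\sigma\in[k]^n$, the \emph{orthant} of $\sigma$ is the Boolean cube $\prod_i\{0,\sigma_i\}$.
Ward and \v{Z}ivn\'y~\cite{WZ16} proved that $f$ is $k$-submodular if and only if it is submodular on every orthant and, at every zero coordinate of every point, the marginal values of any two distinct labels have nonnegative sum.
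In particular, a monotone function that is submodular on every orthant is $k$-submodular.

\section{Lower Bound}

Both main theorems follow from the next statement, with $p=1/2$ and $p=1/(k+1)$ respectively.
In this section, constants may depend on $p$.

\begin{theorem}\label{thm:lb}
For every $p\in(0,1/2]$ there are $\varepsilon_0,\gamma>0$ with the following property.
For all large $n$, there are a set $V\subseteq[n]$ of constant size, a positive integer $M^*=2^{O(n\log n)}$, and YES and NO distributions over monotone functions $F:2^{[n]}\to\mathbb{Z}$.
Every such $F$ vanishes on the sets disjoint from $V$ and has $F([n])=M^*$. Moreover:
\begin{enumerate}
\item[(a)] Every YES function is supermodular.
\item[(b)] For every NO function $F$ and every supermodular $G$ with $G(\emptyset)\le0$, we have $\mu(G\ne F)\ge\varepsilon_0$.
\item[(c)] The acceptance probabilities of any deterministic algorithm with at most $2^{\gamma n}$ queries differ by $o(1)$ between the two distributions.
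\end{enumerate}
\end{theorem}

Section~\ref{sec:construction} defines the distributions.
Section~\ref{sec:correctness} proves (a) and (b), and Section~\ref{sec:indist} proves (c).
Section~\ref{sec:final} deduces the main theorems.

\subsection{Construction}\label{sec:construction}

\paragraph{Parameters.}
A \emph{block} is a set of $q$ coordinates, identified with $\mathbb Z_q$.
Let $\nu$ be the distribution $\mu$ on one block, conditioned on the set being nonempty. Put
\[
w(o):=\frac{p(1-p)^o}{1-(1-p)^q}\quad(0\le o<q),\qquad
\beta:=\E_{\mathbf X\sim\nu}\Bigl[\frac q{|\mathbf X|}\Bigr],\qquad
\kappa:=\beta\sum_o w(o)^2 .
\]
As $q\to\infty$, we have $\sum_o w(o)^2\to p/(2-p)$.
Also $\beta\to1/p$, by the Chernoff bound and $q/|\mathbf X|\le q$.
Hence $\kappa\to1/(2-p)\le2/3$, and we can fix an even constant $q\ge24$ with
\begin{equation}\label{eq:q}
\kappa\le\frac34,\qquad (1-p)^{q/2}\le\frac1{100q},\qquad (eq^2/2)^{2/q}\le2^{1/50}.
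\end{equation}
Let $m$ be the largest multiple of $8q$ with $(3q+4)m+2\le n$, and put $N:=2^{m/8}$ and $L:=2^{m/50}$.
By~\eqref{eq:q}, a set of size $qm$ has at most $L$ subsets of size at most $2m/q$.

There are two \emph{action} coordinates and $u:=3qm$ \emph{data} coordinates.
The remaining coordinates, at least $4m$ of them, are \emph{control} coordinates.
The set of data coordinates is $U=A_1\cup A_2\cup B$, where each of the three groups consists of $m$ blocks.
We regard $A_1$ and $A_2$ as copies of one set $A$.
Points are written $(X,\tau,R)$, where $X\subseteq U$, the \emph{slice} $\tau\in\{00,10,01,11\}$ gives the action coordinates, and $R$ is a set of control coordinates.

Write $X_d$ for the part of $X$ in block $d$, and $b(X)$ for the number of blocks that $X$ meets. Let
\[
\Phi(X):=|X|-b(X)=\sum_d(|X_d|-1)_+ .
\]
This function is monotone and supermodular.
Call $X$ \emph{thin} if $\Phi(X)=0$.
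Call a subset of $A$ \emph{long} if it is thin and has at least $m-m/q$ elements.

\paragraph{Scans and colors.}
For each $\ell\le m$, a table $h_\ell$ assigns an element of $\mathbb Z_q$ to every sequence in $\{0,\dots,q-1\}^{d}$ with $0\le d<\ell$.
To \emph{scan} a set $X\subseteq A$ with $b(X)=\ell$, visit its nonempty blocks in order.
In the $d$-th of them, start at position $h_\ell(o_1,\dots,o_{d-1})$ and probe the positions cyclically until an element of $X$ is found.
Let $o_d$ be the number of failed probes in this block.
The elements found form a thin set $t(X)\subseteq X$.

For a set $J$ of blocks of $A$, let $\nu_J$ be the distribution in which the blocks of $J$ are independent samples from $\nu$ and the other blocks are empty.
A \emph{transversal} of $J$ consists of one element $t_d$ from each block $d\in J$.
Its \emph{lift} is the random superset whose density with respect to $\nu_J$ is
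\[
\chi(X,t):=\prod_{d\in J}\frac{q\,\one[t_d\in X_d]}{|X_d|}.
\]
By symmetry, each factor has mean $1$ under $\nu$.
So the blocks of a lift are independent, and in block $d$ every pattern containing $t_d$ has probability at least $p^q$.

\begin{lemma}\label{lem:colors}
For large $m$, there are tables $h_\ell$ and a coloring $\pi$ of the thin subsets of $A$ with $N$ colors such that the following hold.
\begin{enumerate}
\item[(a)] Distinct long subsets of one thin set have distinct colors.
\item[(b)] Let $|J|\ge m-m/q$, let $\mathbf X\sim\nu_J$, and let $j$ be a color.
Then $\pi(t(\mathbf X))=j$ with probability at least $1/(2N)$.
Conditioned on this event, the lift of $t(\mathbf X)$ has a density of $L^2(\nu_J)$-norm at most $q$.
\end{enumerate}
\end{lemma}

We prove this in Section~\ref{sec:colors}. Fix such tables and such a coloring.

\paragraph{Keys.}
Split each block of $B$ into two halves.
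A \emph{key} is a subset of $B$ made of one half of each block.
Fix a family $\mathcal K$ of $2N$ keys, any two of which differ in at least $m/4$ blocks.
It can be chosen greedily, because by Hoeffding's inequality each key excludes at most an $e^{-m/8}$ fraction of all keys. Put
\[
\score_H(X):=(|X\cap H|-7m/8)_+ .
\]
If $X$ is thin and $H\ne H'$ lie in $\mathcal K$, then $|X\cap H|+|X\cap H'|\le7m/4$.
So a thin set has positive score for at most one key of $\mathcal K$, and that score is at most $m/8$.

The only randomness in the two distributions is a pair of injections $\phi_1,\phi_2$ from the colors to $\mathcal K$.
\begin{itemize}
\item In the YES distribution, the pair is uniform among those with disjoint images.
\item In the NO distribution, the pair is uniform among those with equal images.
\end{itemize}
For $i\in\{1,2\}$ and $X\subseteq U$, define
\[
\xi_i(X):=\sum_{s\subseteq A_i\text{ long}}\one[s\subseteq X]\cdot\score_{\phi_i(\pi(s))}(X).
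\]
Each summand is a product of nonnegative monotone supermodular functions, so $\xi_i$ is supermodular.
If $X$ is thin, the keys of the long sets $s\subseteq X\cap A_i$ are distinct, by Lemma~\ref{lem:colors}(a).
In the YES case, they also differ from the keys of the other group.
Therefore, for thin $X$,
\begin{equation}\label{eq:xi}
0\le\xi_i(X)\le m/8,\qquad\text{and in the YES case}\qquad \xi_1(X)+\xi_2(X)\le m/8 .
\end{equation}

\paragraph{Extension to the cells.}
The \emph{$i$-th scan} of $X\subseteq A_i\cup B$ first scans $X\cap A_i$, with some outcome $s$.
It then visits the nonempty blocks of $X\cap B$ in order.
In each, it probes the half that lies in the key $\phi_i(\pi(s))$ and then the other half, each in a fixed order, and stops at the first element of $X$.
Let $t_i(X)$ be the thin set of all elements found.
Note that $t_i(X)=X$ when $X$ is thin.

The \emph{cell} of a thin set $t$ is $\{X:t_i(X)=t\}$.
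Its members meet the same blocks and give the same sequence of probes and answers.
It is a subcube with bottom $t$, whose free coordinates are the unprobed ones in the blocks that $t$ meets.
With $Z:=u^4$ and $K:=Z^{u+3}$, define
\begin{align*}
\Lambda_i(X)&:=\sum_{j\ge1}Z^{u+1-j}\,\one[\text{the $j$-th probe of the $i$-th scan of $X$ exists and succeeds}],\\
E_i(X)&:=\Phi(X)\bigl(Z^{u+2}+Z^{u+1}b(X)^2+\Lambda_i(X)\bigr)+\xi_i(t_i(X)).
\end{align*}
There are at most $u$ probes, so $E_i$ takes integer values in $[0,K]$.
It equals $\xi_i$ on thin sets.
It is modular on each cell, since there $\Phi(X)=|X|-|t|$ and all other terms are constant.
For $X\subseteq U$, write $E_i(X)$ for $E_i(X\cap(A_i\cup B))$.

Define the \emph{core function} by
\begin{align*}
F_0(X,00)&:=0, & F_0(X,10)&:=K|X|+E_1(X),\\
F_0(X,01)&:=K|X|+E_2(X), & F_0(X,11)&:=2K|X|+2K\Phi(X)+m/8,
\end{align*}
and let $M:=F_0(U,11)$.

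\paragraph{The control network.}
Arrange control coordinates in layers $C_0,\dots,C_r$ with $|C_j|=2^jc_0$, where $c_0$ is a constant and $r$ is the least index with $|C_r|\ge m$.
This uses fewer than $4m$ coordinates; the others are isolated nodes.
Let $C_{r+1}$ be the set of all $3m$ blocks.
Each node of $C_j$, for $j\le r$, has some \emph{children} in $C_{j+1}$.
Let $\paths_d(R)$ be the number of directed paths from $C_0$ to block $d$ whose control nodes all lie in $R$.
The block is \emph{live} if this number is positive, and \emph{dead} otherwise.

\begin{lemma}\label{lem:network}
There are constants $c_0,D$ such that, for large $m$, one can give each node at most $D$ children so that the following holds.
With probability at least $1/2$ over $\mathbf R\sim\mu$, at most $m/(2q)$ blocks are dead.
\end{lemma}

We prove this in Section~\ref{sec:network}.
Fix such a network, let $U_R$ be the union of the live blocks, and define
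\[
F(X,\tau,R):=F_0(X\cap U_R,\tau)+M\sum_d|X_d|\,(\paths_d(R)-1)_+ .
\]
Let $V$ consist of $C_0$ and the action coordinates.
Then $F$ vanishes on every set disjoint from $V$.
The value $M^*:=F([n])$ does not depend on $\phi_1,\phi_2$, and it is $2^{O(n\log n)}$.

\subsection{Correctness}\label{sec:correctness}

Completeness rests on the following lemma, which is proved in Section~\ref{sec:extension}.

\begin{lemma}\label{lem:extension}
The functions $E_1$ and $E_2$ are supermodular.
\end{lemma}

\begin{proposition}[Completeness]\label{prop:complete}
In both distributions, $F$ is monotone. In the YES distribution, it is also supermodular.
\end{proposition}
\begin{proof}
We first treat $F_0$. The differences between neighboring slices are
\[
K|X|+E_i(X)\qquad\text{and}\qquad K|X|+2K\Phi(X)+m/8-E_i(X).
\]
They are monotone because $0\le E_i\le K$, and they are nonnegative at $X=\emptyset$.
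So $F_0$ is monotone, and squares with exactly one action coordinate have nonnegative slack.
Squares inside a slice have nonnegative slack by Lemma~\ref{lem:extension}.
The square spanned by the action coordinates at $X$ has slack
\begin{equation}\label{eq:action}
2K\Phi(X)+m/8-E_1(X)-E_2(X).
\end{equation}
This is positive if $X$ is not thin.
If $X$ is thin, it equals $m/8-\xi_1(X)-\xi_2(X)$, which is nonnegative in the YES case by~\eqref{eq:xi}.

To pass to $F$, extend $F_0$ to nonnegative integer vectors $z$, indexed by the data and action coordinates:
\[
\widehat F(z):=F_0(\operatorname{supp}z)+M\sum_x(z_x-1)_+ .
\]
Increasing $z_x$ by one adds a marginal value of $F_0$ if $z_x=0$, and adds $M$ otherwise.
The marginal values of $F_0$ lie in $[0,M]$.
So these increments are nonnegative, and in the YES case they are nondecreasing in every coordinate of $z$.

We have $F(T)=\widehat F(z(T))$, where $z_x(T)=\one[x\in T]\paths_d(R)$ for $x$ in block $d$, and $z_x(T)=\one[x\in T]$ for an action coordinate.
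Each $z_x$ is a polynomial with nonnegative coefficients in the input bits, so it is monotone and supermodular.
Thus $F$ is monotone.
On any square, $z(\cdot)$ takes values $z$, $z+v$, $z+v'$ and $z''$, with $v,v'\ge0$ and $z''\ge z+v+v'$.
In the YES case,
\[
\widehat F(z'')-\widehat F(z+v')\ge\widehat F(z+v+v')-\widehat F(z+v')\ge\widehat F(z+v)-\widehat F(z).\qedhere
\]
\end{proof}

For soundness, let $G$ be supermodular with $G(\emptyset)\le0$, and put $g:=G-F$ and $\delta:=\mu(g\ne0)$.
Call $(X,R)$ \emph{safe} if $g(X',\tau,R)\le0$ for every $X'\subseteq X$ and both $\tau\in\{00,11\}$.
The next lemma, proved in Section~\ref{sec:safe}, is the purpose of the control network.

\begin{lemma}\label{lem:safe}
A pair $(\mathbf X,\mathbf R)\sim\mu$ is safe with probability $1-O(\delta)$.
\end{lemma}

\begin{proposition}[Soundness]\label{prop:sound}
If $F$ is a NO function, then $\delta=\Omega(1)$.
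\end{proposition}
\begin{proof}
Call $(X,R)$ \emph{bad} if it is not safe, or if $g(X,\tau,R)\ne0$ for some $\tau\in\{10,01\}$.
By Lemma~\ref{lem:safe}, a random pair is bad with probability $O(\delta)$.

\textbf{Fixing a context.}
The \emph{context} of $(X,R)$ consists of $R$, the contents of the dead blocks, and the sets $J_1,J_2$ of live nonempty blocks of $A_1,A_2$.
Call it \emph{good} if at most $m/(2q)$ blocks are dead and $|J_1|,|J_2|\ge m-m/q$.
By~\eqref{eq:q} and Markov's inequality, each $A_i$ has more than $m/(2q)$ empty blocks with probability at most $1/50$.
By Lemma~\ref{lem:network}, the context is therefore good with probability at least $1/4$.
Fix a good context in which the conditional probability of being bad is $\eta=O(\delta)$.

From now on, $R$ and the dead blocks stay fixed, and we write only the live data $(X_1,X_2,Y)$ in the three groups.
Its conditional distribution is $\mu':=\nu_{J_1}\times\nu_{J_2}\times\mu$.
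On the live data, $F$ is the sum of $F_0$ and a modular function that does not depend on the slice.

\textbf{Sampling a center.}
Choose a key $\mathbf H$ uniformly from the common image of $\phi_1$ and $\phi_2$.
Given $\mathbf H$, do the following independently in the three groups.
\begin{itemize}
\item For $i=1,2$, draw $\mathbf X_i\sim\nu_{J_i}$ conditioned on $\phi_i(\pi(t(\mathbf X_i)))=\mathbf H$.
Let $\mathbf s_i:=t(\mathbf X_i)$, and let $\mathbf X_i'$ be a lift of $\mathbf s_i$.
\item Draw $\mathbf Y\sim\mu$ on the live blocks of $B$, and let $\mathbf y$ be the outcome of scanning it with the key $\mathbf H$.
\end{itemize}
The \emph{center} is the thin set $\mathbf c:=(\mathbf s_1,\mathbf s_2,\mathbf y)$. It determines $\mathbf H$, and it is contained in both
\[
\mathbf Q_1:=(\mathbf X_1,\mathbf X_2',\mathbf Y)\qquad\text{and}\qquad \mathbf Q_2:=(\mathbf X_1',\mathbf X_2,\mathbf Y).
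\]
By Lemma~\ref{lem:colors}(b), $\mathbf X_1$ has density at most $2$ with respect to $\nu_{J_1}$.
Given $\mathbf X_1$, which determines $\mathbf H$, the density of $\mathbf X_2'$ has $L^2$-norm at most $q$.
So the density of $\mathbf Q_1$ has $L^2(\mu')$-norm at most $2q$, and the same holds for $\mathbf Q_2$.
By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
\Pr[\mathbf Q_1\text{ or }\mathbf Q_2\text{ is bad}]\le4q\sqrt\eta .
\end{equation}

\textbf{Changes forced by a center.}
A block of $B$ contributes an element to $\mathbf y\cap\mathbf H$ unless it is dead or $\mathbf Y$ misses its half in $\mathbf H$.
By~\eqref{eq:q} and Markov's inequality, with probability at least $1/2$ we have $|\mathbf y\cap\mathbf H|\ge m-m/q>15m/16$.
Condition on a center $c$ with this property.
Both $s_1$ and $s_2$ are long and have the key $H$, so $\xi_1(c),\xi_2(c)>m/16$.
By~\eqref{eq:action}, the action square at $c$ has negative slack for $F$.
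Since its slack for $G$ is nonnegative, one of the following holds:
\[
g(c,00)>0,\qquad g(c,11)>0,\qquad g(c,10)<0,\qquad g(c,01)<0.
\]
In the first two cases, $\mathbf Q_1$ is not safe, because it contains $c$.

Consider the third case.
Given $c$, the set $\mathbf Q_1$ ranges over a subcube with bottom $c$: the pair $(\mathbf X_1,\mathbf Y)$ ranges over the cell of $s_1\cup y$, and $\mathbf X_2'$ over the supersets of $s_2$ within the blocks of $J_2$.
On this subcube $F(\cdot,10)$ is modular, so $g(\cdot,10)$ is supermodular.
The blocks of $\mathbf Q_1$ are conditionally independent, and every pattern on the free coordinates of a block has probability at least $p^q$.
By Lemma~\ref{lem:prop}, $\mathbf Q_1$ is bad with probability at least $p^q$.
The fourth case is the same with $\mathbf Q_2$.

Thus the probability in~\eqref{eq:cs} is at least $p^q/2$.
Hence $\eta\ge(p^q/(8q))^2$, and so $\delta=\Omega(1)$.
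\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:extension}}\label{sec:extension}

Consider the square spanned by $x,y$ at $X\subseteq A_i\cup B$.
A term with values in $[0,a]$ contributes at least $-2a$ to its slack.
By~\eqref{eq:xi}, the term $\xi_i(t_i(\cdot))$ has values in $[0,u]$.

\paragraph{Both elements lie in blocks that $X$ meets.}
All four corners meet the same blocks, so their scans agree until $x$ or $y$ is probed.
If neither is probed, the square lies in one cell and its slack is zero.
Otherwise, suppose that $x$ is probed first, at step $j\le u$.
On the four corners,
\[
E_i=\Phi\cdot\bigl(\text{constant}+Z^{u+1-j}\,\one[x\text{ is present}]\bigr)+\text{remainder}.
\]
The remainder comes from the later probes and from $\xi_i$, and it lies in $[0,3uZ^{u-j}]$.
Each of $x,y$ increases $\Phi$ by one.
So the constant contributes zero slack, and the indicator contributes $Z^{u+1-j}$.
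The total is at least $Z^{u-j}(Z-6u)>0$.

\paragraph{The element $x$ lies in a block that $X$ misses.}
Write
\[
E_i=Z^{u+2}\,\Phi+Z^{u+1}\,\Phi b^2+\text{remainder}.
\]
The remainder lies in $[0,3uZ^u]$, so it contributes more than $-Z^{u+1}$. There are three cases.

\emph{The block of $y$ is met by $X$.}
The slack of $\Phi$ is $0$, and that of $\Phi b^2$ is $2b(X)+1$. The total is positive.

\emph{The elements $x,y$ lie in the same block.}
The slack of $\Phi$ is $1$, and that of $\Phi b^2$ is at least $-2u^3$.
The total exceeds $Z^{u+1}(Z-2u^3-1)>0$.

\emph{The element $y$ lies in another block that $X$ misses.}
Now $\Phi$ is constant on the square, and the slack of $\Phi b^2$ is $2\Phi(X)$.
If $\Phi(X)\ge1$, the total is positive.
If $\Phi(X)=0$, all four corners are thin, and on them $E_i$ equals the supermodular function $\xi_i$.
\hfill\qed

\subsubsection{Proof of Lemma~\ref{lem:safe}}\label{sec:safe}

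We may assume $\delta<p^{|V|}$, since otherwise there is nothing to prove.

\paragraph{The bottom of each slice.}
We claim that $g(\emptyset,\tau,\emptyset)\le0$ for $\tau\in\{00,11\}$.
For $\tau=00$ this is the hypothesis on $G$.
Since $\delta<p^{|V|}$, some $(X,R)$ with $R\cap C_0=\emptyset$ has $g(X,00,R)=g(X,11,R)=0$.
All blocks are dead for this $R$, so supermodularity gives
\[
G(\emptyset,11,\emptyset)-G(\emptyset,00,\emptyset)\le G(X,11,R)-G(X,00,R)=m/8=F(\emptyset,11,\emptyset).
\]
This proves the claim.
Now fix $\tau\in\{00,11\}$, and regard $F,G,g$ as functions of $T=X\cup R$ in this slice.

\paragraph{Ordering the coordinates.}
List the \emph{units} $W_1,W_2,\dots$ as follows: first the isolated nodes, then the other control nodes layer by layer, and then the blocks.
Each node or block is one unit.
Let $W_j^+$ consist of the coordinates of $W_j$ and of its children, if it has any.
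Then $|W_j^+|\le\Delta:=1+Dq$, and $W_j^+$ misses all earlier units.
Let $T_{<j}$ be the part of $T$ in the earlier units.
For every $S\subseteq W_j$,
\begin{equation}\label{eq:local}
F(T\cup S)-F(T)=F(T_{<j}\cup S)-F(T_{<j})\qquad\text{whenever }T\cap W_j^+=\emptyset .
\end{equation}
Indeed, for a control node both sides are zero, because adding it creates no path to a nonempty block.
For a block, $T_{<j}$ contains all of $R$, and for fixed $R$ the function $F$ is a sum of functions of single blocks in this slice.

\paragraph{Stopping at the first failure.}
Say that $T$ \emph{fails at $j$} if $g(T_{<j}\cup S)>g(T_{<j})$ for some $S\subseteq W_j$.
Whether the first failure occurs at $j$ depends only on $T_{<j}$.
Fix a value of $T_{<j}$ for which it does, together with a witness $S$.
By~\eqref{eq:local} and supermodularity of $G$, every completion $T$ that misses $W_j^+$ satisfies $g(T\cup S)>g(T)$.
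So, however the remaining coordinates outside $W_j^+$ are set, some pattern on $W_j^+$ makes $g$ nonzero.

Given a first failure at $j$, we therefore have $g(\mathbf T)\ne0$ with probability at least $p^{\Delta}$.
These events are disjoint for different $j$, and $g(\mathbf T)\ne0$ has probability at most $\delta/p^2$ within the slice.
Hence $\mathbf T\sim\mu$ fails somewhere with probability at most $\delta/p^{\Delta+2}$.

\paragraph{Sets that never fail.}
Suppose that $T=X\cup R$ never fails, and let $T'=X'\cup R$ with $X'\subseteq X$.
For $S=T'\cap W_j$,
\begin{align*}
G(T'_{<j}\cup S)-G(T'_{<j})&\le G(T_{<j}\cup S)-G(T_{<j})\\
&\le F(T_{<j}\cup S)-F(T_{<j})=F(T'_{<j}\cup S)-F(T'_{<j}).
\end{align*}
The equality holds for a control node because $T'_{<j}=T_{<j}$, and for a block because $F$ is a sum over blocks.
Summing over $j$ gives $g(T')\le g(\emptyset)\le0$.
A union bound over the two slices completes the proof.
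\hfill\qed

\subsubsection{Proof of Lemma~\ref{lem:colors}}\label{sec:colors}

Let $|J|=\ell$, and let $\lambda$ be the distribution of $t(\mathbf X)$ for $\mathbf X\sim\nu_J$.
For any table $h_\ell$, the sequences $o=(o_1,\dots,o_\ell)$ correspond bijectively to the transversals $t^o$ of $J$, and $\lambda(t^o)=\prod_dw(o_d)$.
The lift of $t(\mathbf X)$ has density
\[
\rho(X):=\sum_t\lambda(t)\chi(X,t).
\]
All norms below are in $L^2(\nu_J)$.

\paragraph{Choosing the tables.}
Choose the entries of $h_\ell$ independently and uniformly.
Let $o\ne o'$ have a longest common prefix of length $s$.
The expectation of $\chi(\mathbf X,t^o)\chi(\mathbf X,t^{o'})$ over $\mathbf X$ and $h_\ell$ factors over the blocks, because different blocks use different table entries.
The first $s$ factors equal $\beta$, and the next is at most $\beta$ by Cauchy--Schwarz.
In each later block, the two selected positions are independent and uniform, so the factor is $1$.
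The pairs with a given $s$ have total weight at most $(\sum_ow(o)^2)^s$.
Including the pairs with $o=o'$, we get
\[
\E\|\rho\|^2\le\beta\sum_{s<\ell}\kappa^s+\kappa^\ell\le4q+1\le5q .
\]
Fix $h_\ell$ with $\|\rho\|^2\le5q$. This condition depends on $J$ only through $\ell$.

\paragraph{Choosing the coloring.}
Identify the colors with $\mathbb F_2^{m/8}$, and let $\pi(t):=\mathbf v_0+\sum_{x\in t}\mathbf v_x$ for independent uniform vectors $\mathbf v_0$ and $\mathbf v_x$, $x\in A$.
Distinct sets receive pairwise independent uniform colors.
Two long subsets of one thin set differ in at most $2m/q$ elements.
A union bound over the possible symmetric differences shows that (a) fails with probability at most $L/N=o(1)$.

For a color $j$, put $\rho_j(X):=N\sum_{t:\pi(t)=j}\lambda(t)\chi(X,t)$. By pairwise independence,
\[
\E\|\rho_j-\rho\|^2\le N\sum_t\lambda(t)^2\,\|\chi(\cdot,t)\|^2=N\kappa^\ell .
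\]
There are at most $L$ sets $J$ with $|J|\ge m-m/q$, and each has $\kappa^\ell\le(3/4)^{0.9m}\le2^{-0.37m}$.
So $\|\rho_j-\rho\|\le1/2$ for all these $J$ and all $j$, except with probability $4LN^22^{-0.37m}=o(1)$.
Fix a coloring with this property and with (a).

The mean of $\rho_j$ under $\nu_J$ is $N\Pr[\pi(t(\mathbf X))=j]$.
It is at least $1/2$, because $\rho$ has mean $1$.
The conditional density in (b) is $\rho_j$ divided by its mean, so its norm is at most $2\sqrt{5q}+1\le q$.
\hfill\qed

\subsubsection{Proof of Lemma~\ref{lem:network}}\label{sec:network}

Put $\alpha:=1/(6q)$, and let each node of $C_j$ choose $D$ independent uniform children.
Take $S\subseteq C_j$ of density at least $p/2$ and $S'\subseteq C_{j+1}$ of density at least $\alpha$.
They are joined by no edge with probability at most $(1-\alpha)^{Dp|C_j|/2}$.
Since $|C_{j+1}|\le3|C_j|$, there are at most $2^{4|C_j|}$ such pairs.
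For a large constant $D$, we can therefore choose the edges of each layer so that every such pair is joined.

Call a node \emph{reached} if it lies in $\mathbf R$ and either belongs to $C_0$ or has a reached parent.
Suppose that $j=0$, or that at least a $p/2$ fraction of $C_{j-1}$ is reached.
Given the earlier layers, the number of reached nodes in $C_j$ is binomial, with mean at least $3p|C_j|/4$ and variance at most $p|C_j|$.
By Chebyshev's inequality, it is below $p|C_j|/2$ with probability at most $16/(p|C_j|)$.
These probabilities sum to at most $32/(pc_0)$, which is at most $1/2$ for $c_0\ge64/p$.
If no layer falls short, fewer than $3m\alpha=m/(2q)$ blocks are dead.
\hfill\qed

\subsection{Indistinguishability}\label{sec:indist}

\begin{lemma}\label{lem:indist}
For a deterministic algorithm making at most $2^{m/50}$ queries, the acceptance probabilities under the two distributions differ by $o(1)$.
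\end{lemma}
\begin{proof}
Values in slices $00$ and $11$ do not depend on $\phi_1,\phi_2$.
A value in another slice involves a single $E_i$.
Let $s$ be the outcome of scanning the live data in $A_i$; it can be computed without knowing $\phi_i$.
The value is determined by $\phi_i$ at the colors of $s$ and of its long subsets, and there are at most $L$ such colors.
So the algorithm can be simulated with at most $\ell:=2^{m/50}L$ adaptive lookups of distinct entries of $\phi_1$ and $\phi_2$.

In the YES distribution, the answers are uniformly random distinct keys.
In the NO distribution, we can write $\phi_2=\phi_1\circ\psi$, where $\phi_1$ is a uniform injection and $\psi$ is an independent uniform permutation of the colors.
Fix a transcript with distinct answers, in which $\phi_i$ is looked up on the set $I_i$.
Its probability under NO is its probability under YES multiplied by
\[
\Pr[\psi(I_2)\cap I_1=\emptyset]\ge1-\ell^2/N .
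\]
The two distributions of transcripts are thus within total variation distance $\ell^2/N=2^{4m/50-m/8}=o(1)$.
\end{proof}

Since $m\ge n/(4q)$ for large $n$, this lemma and Propositions~\ref{prop:complete} and~\ref{prop:sound} prove Theorem~\ref{thm:lb} with $\gamma=1/(200q)$.

\subsection{Proofs of the main theorems}\label{sec:final}

In each case, we turn $F$ into a function $f$ whose values can be computed with one query to $F$.
We show that YES functions give members of the class, and that NO functions give functions at constant distance from it.
A tester would then have acceptance probabilities differing by at least $1/3$ between the two distributions, and so would some fixing of its coins.
By Theorem~\ref{thm:lb}(c), it makes more than $2^{\gamma n}$ queries.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p=1/2$ and $\varepsilon:=\min(\varepsilon_0,2^{-|V|})$.

If all members of $\mathcal P$ are monotone, put $f(S):=1-F([n]\setminus S)/M^*$.
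This function is normalized, monotone and $[0,1]$-valued, and it is submodular in the YES case.
Suppose that $f'\in\mathcal P$ is at distance less than $\varepsilon$ from $f$.
Then $G(T):=M^*(1-f'([n]\setminus T))$ is monotone and supermodular.
It agrees with $F$ on some set disjoint from $V$, so $G(\emptyset)\le0$.
By Theorem~\ref{thm:lb}(b), $F$ is not a NO function.

If all members of $\mathcal P$ are nonnegative at $\emptyset$, put $f(S):=(|S|-F(S)/M^*)/n$.
Since the marginal values of $F$ lie in $[0,M^*]$, this function is again normalized, monotone and $[0,1]$-valued, and it is submodular in the YES case.
Every $f'\in\mathcal P$ gives a supermodular function $G(S):=M^*(|S|-nf'(S))$ with $G(\emptyset)\le0$.
So Theorem~\ref{thm:lb}(b) applies directly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
Take $p=1/(k+1)$, and let $T(x)$ be the set of zero coordinates of $x$.
Put $f(x):=M^*-F(T(x))$.
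In the YES case, $f$ is monotone and submodular on every orthant, so it is $k$-submodular.

Now let $F$ be a NO function, let $f'$ be $k$-submodular at distance $\delta$ from $f$, and put $G:=M^*-f'$.
For $\sigma\in[k]^n$, let $G_\sigma(T)$ be the value of $G$ at the point obtained from $\sigma$ by zeroing the coordinates in $T$.
Each $G_\sigma$ is supermodular, and the average of $\mu(G_\sigma\ne F)$ over $\sigma$ is $\delta$.
By Theorem~\ref{thm:lb}(b), the value $G(\sigma)=G_\sigma(\emptyset)$ is therefore positive for all but a $\delta/\varepsilon_0$ fraction of the points $\sigma$.

Draw $\mathbf x$ uniformly from $\{0,\dots,k\}^n$.
For each zero coordinate, independently choose a uniform ordered pair of distinct labels in $[k]$.
Filling in the first labels gives $\boldsymbol\sigma$, and filling in the second gives $\boldsymbol\sigma'$.
Each of these points is uniform in $[k]^n$, and $\boldsymbol\sigma\sqcap\boldsymbol\sigma'=\boldsymbol\sigma\sqcup\boldsymbol\sigma'=\mathbf x$. Hence
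\[
2G(\mathbf x)\ge G(\boldsymbol\sigma)+G(\boldsymbol\sigma')>0
\]
with probability at least $1-2\delta/\varepsilon_0$.
On the other hand, $G(\mathbf x)=F(T(\mathbf x))=0$ with probability at least $2^{-|V|}-\delta$.
It follows that $\delta\ge\varepsilon_02^{-|V|}/3$.
\end{proof}

\section*{AI Disclosure}

The construction, the proofs and the text of this paper were produced by Claude, an AI system.

\begin{thebibliography}{NWF78}

\bibitem[BB17]{BB17} E.~Blais and A.~Bommireddi. Testing submodularity and other properties of valuation functions. In \emph{ITCS}, 2017. arXiv:1611.07879.

\bibitem[BK20]{BK20} U.~Bhaskar and G.~Kumar. Partial function extension with applications to learning and property testing. In \emph{ISAAC}, 2020. arXiv:1812.05821.

\bibitem[CS13]{CS13} D.~Chakrabarty and C.~Seshadhri. Optimal bounds for monotonicity and Lipschitz testing over hypercubes and hypergrids. In \emph{STOC}, 2013.

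\bibitem[FMV11]{FMV11} U.~Feige, V.~Mirrokni, and J.~Vondr\'ak. Maximizing non-monotone submodular functions. \emph{SIAM Journal on Computing}, 40(4), 2011.

\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{Journal of the ACM}, 45(4), 1998.

\bibitem[HP26]{HP26} T.~Haris and D.~Palit. Testing $k$-submodularity. arXiv:2606.30433, 2026.

\bibitem[LLN06]{LLN06} B.~Lehmann, D.~Lehmann, and N.~Nisan. Combinatorial auctions with decreasing marginal utilities. \emph{Games and Economic Behavior}, 55(2), 2006.

\bibitem[NWF78]{NWF78} G.~Nemhauser, L.~Wolsey, and M.~Fisher. An analysis of approximations for maximizing submodular set functions I. \emph{Mathematical Programming}, 14, 1978.

\bibitem[PRR03]{PRR03} M.~Parnas, D.~Ron, and R.~Rubinfeld. On testing convexity and submodularity. \emph{SIAM Journal on Computing}, 32(5), 2003.

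\bibitem[PY26]{PY26} D.~Palit and Y.~Yoshida. Submodularity is barely testable. arXiv:2611.02374, 2026.

\bibitem[RY13]{RY13} S.~Raskhodnikova and G.~Yaroslavtsev. Learning pseudo-Boolean $k$-DNF and submodular functions. In \emph{SODA}, 2013.

\bibitem[SV14]{SV14} C.~Seshadhri and J.~Vondr\'ak. Is submodularity testable? \emph{Algorithmica}, 69(1), 2014. arXiv:1008.0831.

\bibitem[W\v{Z}16]{WZ16} J.~Ward and S.~\v{Z}ivn\'y. Maximizing $k$-submodular functions and beyond. \emph{ACM Transactions on Algorithms}, 12(4), 2016.

\end{thebibliography}

\appendix

\section{A Sublinear Tester}\label{app:tester}

One of the two repairs in~\cite{SV14} preserves monotonicity. It gives the following upper bound.

\begin{proposition}
Monotone submodularity has a nonadaptive $\varepsilon$-tester with one-sided error that makes $O(n^2(3/2)^n/\varepsilon)$ queries.
\end{proposition}
\begin{proof}
Let $F(T):=-f([n]\setminus T)$.
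Call $T$ a \emph{witness} if it is the top of an edge along which $F$ decreases, or the top of a square with negative slack.
This can be checked with $O(n^2)$ queries.

The indicator of the supersets of $T$ is monotone and supermodular.
It increases along every edge with top $T$ and has slack $1$ on every square with top $T$.
Adding a large multiple of it for each witness therefore repairs $F$.
So if $f$ is at distance at least $\varepsilon$ from monotone submodularity, then $\sum_T2^{-|T|}\ge\varepsilon$, where the sum is over witnesses.

Sample a set by including each element independently with probability $1/3$.
It equals $T$ with probability $(2/3)^n2^{-|T|}$, so it is a witness with probability at least $\varepsilon(2/3)^n$.
The tester draws $O((3/2)^n/\varepsilon)$ such sets and rejects if one of them is a witness.
\end{proof}

\end{document}
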